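\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assu}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\eps{\varepsilon}
\newcommand\un{\mathbf{1}}

\title{Conditional propagation of chaos through blow-ups\\ for particles interacting through hitting times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ particles that fire when they hit a threshold. Each firing pushes the whole system towards the threshold by $\alpha/N$, and the particles also exchange centred signals of order $1/\sqrt N$. As $N\to\infty$, the central limit theorem turns these signals into a Brownian motion $W$ shared by all particles. The limit is a conditional McKean--Vlasov equation whose solutions can blow up, that is, jump. It includes the supercooled Stefan problem with transport noise, the contagion model of Ledger and S\o jmark, and the leaky integrate-and-fire network with common noise. In the presence of blow-ups it was not known whether this equation has only one solution, nor whether the limits of the particle system carry a common randomness other than $W$. We prove pathwise uniqueness, strong existence and conditional propagation of chaos for all times, for every initial law that is subcritical at the threshold. For the Stefan problem the rate of convergence is $N^{-1/2}$, uniformly in time. The proof shows that the solution depends continuously on the path of the common noise at almost every path.
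\end{abstract}

\noindent\textit{MSC:} 60K35, 60H10, 80A22, 92B20.

\noindent\textit{Keywords:} Conditional propagation of chaos, common noise, diffusive scaling, supercooled Stefan problem, integrate-and-fire neurons, blow-up.

\section*{Introduction}

The object of this article is a system of $N$ particles on the real line which, informally, solves
\begin{equation}\label{eq:intro}
X^{N,i}_t=X^i_0+\int_0^tb(s,X^{N,i}_s)\,ds+\beta B^i_t+H^N_t-\frac\alpha N\sum_{j=1}^NM^{N,j}_t+\iota M^{N,i}_t .
\end{equation}
The $B^i$ are independent Brownian motions. Particle $i$ \emph{fires} when it reaches the threshold $0$, and $M^{N,i}_t$ counts its firings up to time $t$. We treat two cases together. If $\iota=0$, a particle fires at most once. It may then be read as a bank which defaults and inflicts a loss on the others, or as a unit of heat absorbed by a freezing front. If $\iota=1$, a particle is moved up by $1$ each time it fires. Then $1-X^{N,i}$ is the potential of an excitatory integrate-and-fire neuron.

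The term $H^N$ describes a second, balanced, interaction. Each particle $j$ emits signals at rate $f(X^{N,j})$. After a transmission delay $r>0$, a signal moves all particles by the same amount $u/\sqrt N$, where $u$ is random and centred. This is the diffusive scaling of \citet{ELL}, who studied it for neurons that spike at a Lipschitz rate. They showed that the central limit theorem creates a Brownian motion $W$, absent from the finite system, and that the particles become independent conditionally on $W$. Quantitative versions are given by \citet{BL}.

Let us see what this mechanism predicts for \eqref{eq:intro}. The martingale $H^N$ has small jumps, and its bracket grows at rate $N^{-1}\sum_jf(X^{N,j}_{t-r})$. If $W$ is the only randomness that the particles share in the limit, empirical averages become conditional expectations given $W$, and one expects
\begin{equation}\label{eq:introlim}
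X_t=X_0+\int_0^tb(s,X_s)\,ds+\beta B_t+\int_0^t\sqrt{\E[f(X_{s-r})|W]}\,dW_s-\alpha\,\E[M_t|W]+\iota M_t .
\end{equation}
For constant $f$ and $\iota=0$, this is the model of \citet{LS21}. If moreover $b=0$, it is the probabilistic form of the supercooled Stefan problem with transport noise \citep{LS24}. For $\iota=1$ it is the network of \citet{DIRT} with a common noise, a feature which goes back to \citet{BH} in the modelling literature.

The feedback in \eqref{eq:introlim} is singular. When enough mass is close to the threshold, a macroscopic fraction of the particles fires at once, and $L_t=\E[M_t|W]$ jumps \citep{CCP,HLS,LS21}. The equation alone does not determine these \emph{blow-ups}. Following \citet{DIRT}, one only keeps the \emph{physical} solutions, which jump no further than the cascade of firings forces them to.

Without common noise, uniqueness of physical solutions of the Stefan problem is known under conditions on the initial density, see \citet{DNS}, \citet{MS} and \citet{Munoz}. The global arguments there use the regularity of the free boundary and of the density. They do not carry over to a boundary that is shaken by a Brownian motion.

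With common noise, \citet{LS21} proved that the particle system is tight and that its limit points are \emph{relaxed} physical solutions, in which one conditions on $W$ and on a possible additional randomness. They left open whether this additional randomness is really present, and whether the solution is unique. Both questions are answered in the weak feedback regime, where $\alpha$ times the supremum of the initial density is less than $1$ and no blow-up occurs \citep{LS20}. Well-posedness is also known when the feedback is smoothed in time \citep{HS}; see \citet{HPRS} for neurons. For monotone coefficients, a minimal solution adapted to $W$ is constructed by \citet{HPRRS} and \citet{LS24}, but this does not exclude other physical solutions, nor does it identify the limit of the particle system. To our knowledge, the two questions have remained open whenever blow-ups can occur.

We answer both. Theorem~\ref{thm:wp} gives pathwise uniqueness among all relaxed physical solutions, and shows that the solution is adapted to $W$. It holds for a general Lipschitz drift and every $\alpha>0$ if $\iota=0$. It holds for a leaky drift and every $\alpha<1$ if $\iota=1$. Apart from a first moment, the only condition on the initial law concerns an arbitrarily small neighbourhood of the threshold. Theorem~\ref{thm:conv} is the conditional propagation of chaos, valid through all blow-ups. For the Stefan problem, Theorem~\ref{thm:rate} gives the rate $N^{-1/2}$, uniformly in time.

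Following \citet{ELL}, we obtain $W$ from the central limit theorem. Their proof and ours both exclude any further common randomness by a comparison with an auxiliary system driven by the same noise. Their comparison is a Gr\"onwall estimate. None is available here, because an arbitrarily small change of the noise can trigger a blow-up. We use order instead. The particle system is trapped between two auxiliary systems of independent particles, driven by the common noise translated by $+\eps$ and by $-\eps$. The Brownian motion that has just been created then closes the gap: a small Cameron--Martin shift lets the late system catch up with the early one, and it hardly changes the law of the noise. What remains is a scalar equation for the common input. Its drift is path dependent and is not Lipschitz, a situation in which strong solutions need not exist \citep{Tsi}. We prove that pathwise uniqueness holds nevertheless, because this drift is a monotone function of the path.

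Several ingredients come from elsewhere. Minimal solutions, and the observation that monotonicity gives continuity at all but countably many translations of the initial law, are due to \citet{CRS}. The short time bound in Section~\ref{sec:rate} is the weak feedback argument of \citet{LS20}. Combining a comparison principle with Girsanov's theorem is a classical route to pathwise uniqueness for Markovian equations \citep{LeGall,GP}. For a regularizing effect of additive common noise in a different mean field setting, see \citet{CJ}.

\medskip
\noindent{\bf Organisation of the paper.} Section~\ref{sec:model} contains the assumptions and the results. Well-posedness is proved in Section~\ref{sec:wp}, convergence in Section~\ref{sec:conv}, and the rate in Section~\ref{sec:rate}. The Appendix collects elementary comparison results and a priori estimates.

\section{Notation, model and main results}\label{sec:model}

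\subsection{Notation}

For a c\`adl\`ag path $y$ we write $\|y\|_t=\sup_{s\le t}|y_s|$ and $\Delta y_t=y_t-y_{t-}$. Counting processes and their averages vanish at time $0-$. If $E$ is a separable Banach space, $\mathcal P_1(E)$ is the set of probability measures on $E$ with a first moment, equipped with the Wasserstein distance $\mathcal W_1$. The letter $C$ stands for a constant which depends on the parameters of the model and may vary from line to line. Further dependence is shown by a subscript.

We fix $\iota\in\{0,1\}$, $\alpha>0$, $\beta\ge0$ and $r>0$. The number of firings required by a position $v$ is
$$
n(v)=\un_{\{v\le0\}}\quad\text{if }\iota=0,\qquad n(v)=\min\{k\in\{0,1,2,\dots\}:v+k>0\}\quad\text{if }\iota=1 .
$$

\subsection{The finite system}

Let $X^i_0$ ($i\ge1$) have law $\nu_0$, let $B^i$ be Brownian motions, and let $\pi^i$ be Poisson measures on $\R_+\times\R_+\times\R$ with intensity $ds\,dw\,\nu(du)$, all of them independent. As in \citet{DIRT}, it is convenient to work with the position $V$ from which the resets have been removed. The finite system is
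\begin{equation}\label{eq:finite}
\left\{\begin{aligned}
V^{N,i}_t&=X^i_0+\int_0^tb(s,X^{N,i}_s)\,ds+\beta B^i_t+H^N_t-\alpha L^N_t,\\
M^{N,i}_t&=\max_{s\le t}n(V^{N,i}_s),\qquad X^{N,i}_t=V^{N,i}_t+\iota M^{N,i}_t,\qquad L^N_t=\frac1N\sum_{j=1}^NM^{N,j}_t,\\
H^N_t&=\frac1{\sqrt N}\sum_{j=1}^N\int_{[0,t]\times\R_+\times\R}u\,\un_{\{w\le f(X^{N,j}_{(s-r)-})\}}\,\pi^j(ds,dw,du),
\end{aligned}\right.
\end{equation}
with $X^{N,i}_s=V^{N,i}_s=X^i_0$ for $s<0$. Cascades stop as early as possible:
\begin{equation}\label{eq:cascade}
\Delta L^N_t=\min\Big\{x\ge0:\ \frac1N\sum_{i=1}^N\big(n(V^{N,i}_{t-}+\Delta H^N_t-\alpha x)-M^{N,i}_{t-}\big)^+\le x\Big\}.
\end{equation}

\begin{assu}\label{ass:1}
The function $b$ is measurable, $b(\cdot,0)$ is bounded, and $b(t,\cdot)$ is $\lambda$-Lipschitz for some $\lambda\ge0$. The function $f$ is Lipschitz and bounded, and $\inf f>0$. If $\iota=1$, then moreover $\alpha<1$ and $b(t,x+1)\le b(t,x)$ for all $t,x$.
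\end{assu}

The last inequality holds for the leaky integrate-and-fire neuron, whose drift is affine and decreasing. The condition $\alpha<1$ rules out infinite cascades.

\begin{assu}\label{ass:2}
The law $\nu$ is centred, has variance $1$ and a finite fourth moment. The law $\nu_0$ is carried by $(0,\infty)$ and has a finite first moment.
\end{assu}

The average in \eqref{eq:cascade} is a nondecreasing right-continuous function of $x$, which is smaller than $x$ for large $x$. So the minimum exists and is a fixed point of this function. Between two firing times, \eqref{eq:finite} is an equation with Lipschitz drift, and the firing times do not accumulate (Lemma~\ref{lem:apriori}). Hence the finite system has a unique solution.

\subsection{The limit system}

We state the limit equation in its relaxed form, so as not to presuppose that $W$ is the only common randomness.

\begin{defi}\label{def:sol}
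Let $(\cG_t)$ be a filtration satisfying the usual conditions and $W$ a $(\cG_t)$-Brownian motion. Let $(X_0,B)$ be distributed as $(X^1_0,B^1)$ and independent of $\cG_\infty$. A \emph{solution} is a c\`adl\`ag process $(X,M)$ such that
\begin{equation}\label{eq:limit}
\left\{\begin{aligned}
V_t&=X_0+\int_0^tb(s,X_s)\,ds+\beta B_t+H_t-\alpha L_t,\qquad H_t=\int_0^t\sqrt{\mu_{s-r}(f)}\,dW_s,\\
M_t&=\max_{s\le t}n(V_s),\qquad X_t=V_t+\iota M_t,\qquad L_t=\E[M_t|\cG_\infty],\qquad\mu_t=\cL(X_t|\cG_\infty),
\end{aligned}\right.
\end{equation}
where $\mu_t=\nu_0$ for $t<0$, the processes $L$ and $\mu(f)$ are c\`adl\`ag and $(\cG_t)$-adapted, and almost surely
\begin{equation}\label{eq:physical}
\E\big[\big(n(V_{t-}-\alpha x)-M_{t-}\big)^+\,\big|\,\cG_\infty\big]\ge x\qquad\text{for all }t\ge0,\ x\in[0,\Delta L_t].
\end{equation}
The solution is \emph{strong} if $L$ and $\mu(f)$ are adapted to the augmented filtration of $W$.
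\end{defi}

The conditional expectations above are integrals with respect to the law of $(X_0,B)$. The usual physical jump condition says that $\Delta L_t$ is the infimum of those $x>0$ for which the particles able to fire and lying in $[0,\alpha x]$ at time $t-$ have conditional mass less than $x$. It implies \eqref{eq:physical}. Our uniqueness statement therefore applies to the physical solutions of the literature.

\begin{assu}\label{ass:3}
There are $\eta_0\in(0,1)$ and $x_0>0$ such that $\alpha\,\nu_0((0,x])\le(1-\eta_0)x$ for all $x\le x_0$.
\end{assu}

This holds for every $\alpha$ if $\nu_0$ has a density that tends to zero at the threshold. It puts no restriction on $\nu_0$ away from the threshold, and so it does not prevent blow-ups.

\begin{thm}\label{thm:wp}
Suppose that Assumptions~\ref{ass:1}--\ref{ass:3} hold.

1. Two solutions with the same $(\cG_t)$, $W$, $X_0$ and $B$ are indistinguishable.

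2. There exists a strong solution. Consequently every solution is strong, and satisfies $L_t=\E[M_t|W]$ and $\mu_t=\cL(X_t|W)$.
\end{thm}

\subsection{Convergence to the limit system}

Fix $T>0$, put $E=L^1([0,T];\R^2)$, and let $\mu^N=N^{-1}\sum_{i=1}^N\delta_{(X^{N,i},M^{N,i})}\in\mathcal P_1(E)$.

\begin{thm}\label{thm:conv}
Under Assumptions~\ref{ass:1}--\ref{ass:3}, the sequence $(H^N,L^N,\mu^N)$ converges in distribution in $D([0,T],\R)\times L^1([0,T])\times\mathcal P_1(E)$ to $\big(H,L,\cL((X,M)|W)\big)$.

The same holds if $H^N$ is replaced in \eqref{eq:finite} by $\int_0^\cdot\big(N^{-1}\sum_jf(X^{N,j}_{s-r})\big)^{1/2}dW_s$.
\end{thm}

For monotone functions such as $L^N$, convergence in $L^1([0,T])$ implies convergence at every continuity point of the limit in $(0,T)$.

\begin{cor}
For every $k$, $(X^{N,i},M^{N,i})_{i\le k}$ converges in distribution in $E^k$ to $k$ solutions of \eqref{eq:limit} which share the same $W$ and are independent conditionally on $W$.
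\end{cor}

\begin{proof}
By exchangeability, the law of the first $k$ particles is within $k^2/N$ of $\E[(\mu^N)^{\otimes k}]$ in total variation.
\end{proof}

Our last result concerns the Stefan problem. When $f$ is constant, $H^N$ is independent of $(X^i_0,B^i)_i$ and can be coupled with $W$ in any way that preserves this independence.

\begin{thm}\label{thm:rate}
Let $\iota=0$, $b=0$ and $f\equiv\rho^2>0$, and let Assumption~\ref{ass:2} hold. Suppose that $\nu_0$ has a bounded density $q$, with $\alpha q\le1-\eta_0$ on $(0,x_0]$. There is a constant $C$ such that, for all $N$, all $t<T$, all $\eps\ge N^{-1/2}$, and every pair $(H^N,W)$ independent of $(X_0^i,B^i)_i$,
$$
\E|L^N_t-L_t|\le C\eps+P\big(\|H^N-\rho W\|_T>\eps\big).
$$
In particular, for the system driven by $H^N=\rho W$, we have $\sup_{t\ge0}\E|L^N_t-L_t|\le CN^{-1/2}$.
\end{thm}

This is the rate that one has for independent particles. If $H^N$ is the jump process of \eqref{eq:finite} and $\nu$ has an exponential moment, the Koml\'os--Major--Tusn\'ady coupling \citep[Section~7.5]{EK} gives the bound $C_TN^{-1/2}\log N$ for $N\ge2$.

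\begin{rem}
The common noise is essential to our proofs, which say nothing about the case $f\equiv0$. The delay $r$ plays no role when $f$ is constant. We do not treat a nonconstant $f$ without delay, nor initial laws that violate Assumption~\ref{ass:3}.
\end{rem}

\section{Proof of Theorem~\ref{thm:wp}}\label{sec:wp}

We first study the system when the common input is a given path. We then show that almost every path of the noise is a point of continuity for this problem. Finally we solve the equation satisfied by the common input itself. Assumptions~\ref{ass:1}--\ref{ass:3} are in force from now on.

\subsection{Freezing the common noise}

Put
$$
a_t=e^{\lambda t},\qquad\xi_t=X_0+\beta\int_0^ta_s\,dB_s,\qquad G(t,u,k)=\lambda u+a_t\,b(t,u/a_t+\iota k).
$$
The function $G$ is nondecreasing and $2\lambda$-Lipschitz in $u$. It is nonincreasing and $\lambda a_t$-Lipschitz in the integer $k$. For a c\`adl\`ag path $z$, let $(U[z],M[z])$ be the solution of
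\begin{equation}\label{eq:one}
U_t=z_t+\int_0^tG(s,U_s,M_s)\,ds,\qquad M_t=\max_{s\le t}n(U_s/a_s).
\end{equation}
It is built from one jump of $M$ to the next, does not explode because $G$ has linear growth, and is a Borel function of $z$. The path $M[z]$ is right-continuous and piecewise constant. We set $I[z]=U[z]-z$ and $X[z]=U[z]/a+\iota M[z]$.

Integration by parts shows that the first equation of \eqref{eq:limit} is equivalent to
\begin{equation}\label{eq:Y}
aV=U[\xi+Y-\alpha aL],\qquad\text{where}\quad Y_t=\int_0^ta_s\,dH_s+\alpha\lambda\int_0^ta_sL_s\,ds .
\end{equation}
The same holds in the finite system, with $\xi^i$, $Y^N$ and $L^N$. The weight $a$ makes the drift monotone. The price is the second term of $Y$, but this term is the same for all particles and can be regarded as a part of the common noise. The following lemma is proved in the Appendix.

\begin{lem}\label{lem:one}
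Let $z,z'$ be c\`adl\`ag paths and $t\le T$.
\begin{itemize}
\item[(i)] If $z'\le z$ on $[0,t]$, then $U[z']\le U[z]$ and $M[z']\ge M[z]$ on $[0,t]$, and
$$0\le I_t[z]-I_t[z']\le C_T\int_0^t\big(z_s-z'_s+M_s[z']-M_s[z]\big)\,ds.$$
\item[(ii)] Let $u\le t$ and let $k\ge0$ be an integer. If $M_{u-}[z]\le M_{u-}[z']+k$ and $z'+I_u[z']\le z+I_u[z]+k$ on $[u,t]$, then $M_t[z]\le M_t[z']+k$.
\end{itemize}
\end{lem}

Let $Q$ be either the law of $\xi$ or the empirical measure $Q^N$ of $\xi^1,\dots,\xi^N$. For a c\`adl\`ag path $y$ and a nonnegative nondecreasing c\`adl\`ag function $\ell$, define
$$
\Gamma^Q_y[\ell]_t=\int M_t[\xi+y-\alpha a\ell]\,Q(d\xi).
$$
We omit $Q$ when it is the law of $\xi$. The function $\Gamma^Q_y[\ell]$ is nondecreasing and c\`adl\`ag. By Lemma~\ref{lem:one}, it increases when $\ell$ increases or $y$ decreases.

The \emph{graph} of $\ell$ is the set of pairs $(t,x)$ with $x\in[\ell_{t-},\ell_t]$. For such a pair, $\ell^{t,x}$ is the function equal to $\ell$ before $t$ and to $x$ from $t$ on. We call $\ell$ a \emph{supersolution on $[0,T)$} for $y$ if $\Gamma_y[\ell]\le\ell$ on $[0,T)$. We call it \emph{physical} for $(Q,y)$ if
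$$
\Gamma^Q_y[\ell]=\ell\qquad\text{and}\qquad\Gamma^Q_y[\ell^{t,x}]_t\ge x\ \text{ on the graph of }\ell .
$$
By \eqref{eq:physical}, the process $L$ of any solution is almost surely physical for $Y$. By \eqref{eq:cascade}, $L^N$ is physical for $(Q^N,Y^N)$.

For continuous $y$, the minimal solution is
$$
S(y)_t=\inf\{\ell_t:\ \ell\text{ is a supersolution on }[0,T)\text{ for }y,\text{ for some }T>t\}.
$$

\begin{lem}\label{lem:min}
Let $y$ and $y'$ be continuous.
\begin{itemize}
\item[(i)] $S(y)_t\le C_T(1+\|y\|_t)$ for $t\le T$.
\item[(ii)] There is $c>0$ such that $S(y)_\delta\le C(\sqrt\delta+\|y\|_{2\delta})$ whenever $\delta>0$ and $\sqrt\delta+\|y\|_{2\delta}\le c$.
\item[(iii)] $S(y)$ is physical for $y$. If $y'\le y$ on $[0,T)$, then $S(y')\ge S(y)$ on $[0,T)$.
\end{itemize}
\end{lem}

\begin{proof}
Items (i) and (ii) are proved in the Appendix. Write $S=S(y)$. This function is nondecreasing, and it is right-continuous as an infimum of nondecreasing right-continuous functions. If $\ell$ is a supersolution on $[0,T)$, then $\Gamma_y[S]\le\Gamma_y[\ell]\le\ell$ on $[0,T)$. Hence $\Gamma_y[S]\le S$. It follows that $\Gamma_y[S]$ is itself a supersolution, and so $\Gamma_y[S]=S$.

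Suppose that $\Gamma_y[S^{t,x}]_t<x$ at a point of the graph. Then $x<S_t$. By right-continuity, $S^{t,x}$ is a supersolution on $[0,t+\delta)$ for some $\delta>0$, which gives the contradiction $S_t\le x$. Finally, if $y'\le y$ on $[0,T)$, then $S(y')$ is a supersolution on $[0,T)$ for $y$.
\end{proof}

The next lemma says that a physical solution cannot overtake a supersolution which has a head start. We allow for an error, in view of the particle system.

\begin{lem}\label{lem:comp}
Let $\eta>0$ and $y'\le y-3\alpha a_T\eta$ on $[0,T)$. Suppose that, for $t<T$,
$$
\Gamma^Q_y[\ell^{t,x}]_t\ge x-\eta\ \text{ on the graph of }\ell,\qquad\Gamma^Q_{y'}[\ell']_t\le\ell'_t+\eta .
$$
Then $\ell\le\ell'+3\eta$ on $[0,T)$.
\end{lem}

\begin{proof}
Otherwise $\theta=\inf\{t:\ell_t>\ell'_t+3\eta\}<T$. Put $x=\ell'_\theta+3\eta$. Then $\ell_{\theta-}\le x\le\ell_\theta$, and $\ell^{\theta,x}\le\ell'+3\eta$ on $[0,\theta]$. So $y-\alpha a\ell^{\theta,x}\ge y'-\alpha a\ell'$ on $[0,\theta]$, and Lemma~\ref{lem:one} yields
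$$
x-\eta\le\Gamma^Q_y[\ell^{\theta,x}]_\theta\le\Gamma^Q_{y'}[\ell']_\theta\le\ell'_\theta+\eta=x-2\eta,
$$
which is absurd.
\end{proof}

We now introduce
$$
S^+(y)=\inf_{\eps>0}S(y-\eps),\qquad S^-(y)=\sup_{\eps>0}S(y+\eps),\qquad g^\eps(y)=S(y-\eps)-S(y+\eps)\ge0 .
$$
By Lemma~\ref{lem:min}(iii), $S^+(y)_t$ and $S^-(y)_t$ are respectively upper and lower semicontinuous in $y$ for locally uniform convergence. In particular they are Borel. Both are nonincreasing in $y$, their restrictions to $[0,T)$ depend only on that of $y$, and $S^+(y)$ is right-continuous in time. Lemma~\ref{lem:comp} with $\ell'=S(y-\eps)$ shows that every $\ell$ which is physical for $y$ satisfies
\begin{equation}\label{eq:sandwich}
S^-(y)\le S(y)\le\ell\le S^+(y).
\end{equation}
We say that $y$ is \emph{stable} if $S^-(y)=S^+(y)$ at almost every time. In that case $S(y)=S^+(y)$ is the only physical solution for $y$.

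\subsection{Catching up with a translation}

A translation of the noise by a constant is singular with respect to Wiener measure. The following lemma replaces it by a perturbation $h$ which may start from $0$.

\begin{lem}\label{lem:catch}
Let $y$ be continuous, $\eps,\gamma>0$ and $0<u<T$. Let
\begin{equation}\label{eq:m}
m\ge g^\eps_{u-}(y)+C_T\Big(1+\frac1\gamma\Big)\int_0^u\big(\eps+g^\eps_s(y)\big)\,ds,
\end{equation}
where $C_T$ is a suitable constant. If $h\ge0$ is continuous and $h\ge2\eps+\gamma+\alpha a_Tm$ on $[u,T)$, then
$$
S(y-\eps)\le S(y+\eps-h)+m\qquad\text{on }[u,T).
$$
If $b=0$ and $\lambda=0$, this holds with $\gamma=0$ and any $m\ge g^\eps_{u-}(y)$.
\end{lem}

\begin{proof}
For a continuous path $y'$, write $z(y')=\xi+y'-\alpha aS(y')$. This path is nondecreasing in $y'$. Put $z^0=z(y+\eps)$, $z^1=z(y-\eps)$ and $z^2=z(y+\eps-h)$, so that $z^1\le z^0$ and $z^2\le z^0$. Define
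$$
J=I_u[z^0]-I_u[z^1]\ge0,\qquad k=M_{u-}[z^1]-M_{u-}[z^0]+\lceil(J-\gamma)^+\rceil .
$$
We have $z^0-z^1=2\eps+\alpha ag^\eps(y)$ and $\E[M_s[z^1]-M_s[z^0]]=g^\eps_s(y)$. Since $\lceil(J-\gamma)^+\rceil\le(1+1/\gamma)J$, Lemma~\ref{lem:one}(i) gives $\E k\le m$. If $b=0$ and $\lambda=0$, then $J=0$ and $\E k=g^\eps_{u-}(y)$.

Let $\ell=S(y-\eps)$ on $[0,u)$ and $\ell=S(y+\eps-h)+m$ on $[u,T)$. This function is nondecreasing, because $\ell_{u-}\le S(y+\eps)_{u-}+m$. It is enough to show that it is a supersolution on $[0,T)$ for $y-\eps$, and only the times $t\ge u$ need to be checked.

Put $z=\xi+y-\eps-\alpha a\ell$. It coincides with $z^1$ on $[0,u)$, and $z^2\le z-\gamma$ on $[u,T)$ by the condition on $h$. By Lemma~\ref{lem:one}(i),
$$
M_{u-}[z]\le M_{u-}[z^0]+k\le M_{u-}[z^2]+k,\qquad I_u[z^2]\le I_u[z^0]=I_u[z]+J .
$$
Thus $z^2+I_u[z^2]\le z+I_u[z]+k$ on $[u,T)$, and Lemma~\ref{lem:one}(ii) gives $M_t[z]\le M_t[z^2]+k$ there. Taking expectations, we obtain $\Gamma_{y-\eps}[\ell]_t\le S(y+\eps-h)_t+m=\ell_t$.
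\end{proof}

\subsection{Almost every path is stable}

We shall use the Cameron--Martin theorem in the following form. Let $Y=\int_0^\cdot v_s\,dW_s$ with $v$ deterministic, bounded, and $v\ge v_*>0$. If $h_0=0$ and $\dot h\in L^2$, the law of $Y\pm h$ has a density with respect to that of $Y$ whose second moment is at most $\exp(v_*^{-2}\int\dot h^2)$. Hence, for Borel $\Phi$,
\begin{equation}\label{eq:CM}
\big|\E\Phi(Y\pm h)-\E\Phi(Y)\big|\le\E[\Phi(Y)^2]^{1/2}\Big(\exp\Big(v_*^{-2}\int\dot h_s^2\,ds\Big)-1\Big)^{1/2}.
\end{equation}

\begin{prop}\label{prop:stable}
Let $W$ be a $(\cG_t)$-Brownian motion and $Y_t=\int_0^tv_s\,dW_s+\int_0^tc_s\,ds$. Suppose that $c$ is progressively measurable with locally bounded paths, that $v$ lies between two positive constants on each bounded time interval, and that $(v_s)_{s\le t+r}$ is $\cG_t$-measurable for every $t\ge0$. Then $Y$ is almost surely stable.
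\end{prop}

\begin{proof}
We may work on a bounded time interval and stop $c$ when $\int_0^tc_s^2\,ds$ reaches a large level. Girsanov's theorem then removes the drift by an equivalent change of measure, which does not affect the assumptions on $v$. So we suppose that $c=0$. Given $\cG_s$, the process $(Y_{s+t}-Y_s)_{t\le r}$ is now a Wiener integral with a deterministic integrand.

\medskip\noindent
{\it Step 1. The interval $[0,r]$.} We condition on $\cG_0$. Put $\Phi^\pm(y)=\int_0^r\arctan S^\pm(y)_t\,dt$. Fix $K\ge1$, and let $y$ satisfy $\|y\|_{2\delta}\le K\sqrt\delta$. For small $\delta$, Lemma~\ref{lem:min}(ii) gives $g^{\sqrt\delta}(y)\le C_K\sqrt\delta$ on $[0,\delta]$. So Lemma~\ref{lem:catch} applies with
$$
u=\delta,\qquad\eps=\gamma=\sqrt\delta,\qquad m=C_K\sqrt\delta,\qquad h^\delta_t=A\sqrt\delta\,\min(t/\delta,1),
$$
where $A$ depends on $K$ but not on $\delta$. It yields $S^+(y)\le S^-(y-h^\delta)+m$ on $[\delta,r)$. By Doob's inequality, $P(\|Y\|_{2\delta}>K\sqrt\delta)\le C/K^2$. Therefore
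$$
\E\Phi^+(Y)\le\E\Phi^-(Y-h^\delta)+C_K\sqrt\delta+C/K^2 .
$$
We have $\int(\dot h^\delta)^2=A^2$. So the density $D_\delta$ of the law of $Y-h^\delta$ is bounded in $L^2$ as $\delta\to0$. It has mean $1$, and it is measurable with respect to $\mathcal F^W_\delta=\sigma(W_s,s\le\delta)$. By Blumenthal's zero-one law, $\E[\Phi^-(Y)|\mathcal F^W_\delta]\to\E\Phi^-(Y)$ in $L^2$. Hence
$$
\E\Phi^-(Y-h^\delta)=\E\big[D_\delta\,\E[\Phi^-(Y)|\mathcal F^W_\delta]\big]\longrightarrow\E\Phi^-(Y).
$$
Letting $\delta\to0$ and then $K\to\infty$, we get $\E\Phi^+(Y)\le\E\Phi^-(Y)$. Since $S^-\le S^+$, almost surely $S^-(Y)=S^+(Y)$ almost everywhere on $[0,r]$.

\medskip\noindent
{\it Step 2. Induction.} Suppose that this equality holds on $[0,s+r/2]$. We extend it to $[0,s+r]$. For $\kappa\in(0,1]$, let $h$ vanish on $[0,s]$, increase linearly to $\kappa$ on $[s,s+r/4]$, and stay constant afterwards.

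Let $y$ be a path with $S^-(y)=S^+(y)$ almost everywhere on $[0,s+r/2]$. Choose a continuity point $u\in(s+r/4,s+r/2)$ of $S^+(y)$. As $\eps\to0$, both $g^\eps_{u-}(y)$ and $\int_0^ug^\eps_t(y)\,dt$ tend to $0$. So the right-hand side of \eqref{eq:m}, with $\gamma=\kappa/2$ and $T=s+r$, tends to $0$, and Lemma~\ref{lem:catch} applies to $h$ for small $\eps$. In the limit, $S^+(y)\le S^-(y-h)$ on $[u,s+r)$.

Now put $\Phi^\pm(y)=\int_{s+r/2}^{s+r}\arctan S^\pm(y)_t\,dt$. Applying \eqref{eq:CM} conditionally on $\cG_s$, we find
$$
\E\Phi^+(Y)\le\E\Phi^-(Y-h)\le\E\Phi^-(Y)+C_s\kappa .
$$
It remains to let $\kappa\to0$.
\end{proof}

\subsection{The equation of the common input}

For continuous $y$, define $F_t(y)=S^+(y)_{t-}$ and
$$
\Sigma_t(y)^2=\E f\big(X_{(t-r)-}[\xi+y-\alpha aS^+(y)]\big)\quad\text{if }t>r,\qquad\Sigma_t(y)^2=\nu_0(f)\quad\text{if }t\le r,
$$
with $\Sigma>0$. These are Borel functionals. The first depends only on $y|_{[0,t]}$, is nonincreasing in $y$, and satisfies $0\le F_t(y)\le C_T(1+\|y\|_t)$ for $t\le T$. The second depends only on $y|_{[0,(t-r)^+]}$, and $\inf f\le\Sigma^2\le\sup f$. Consider the scalar equation
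\begin{equation}\label{eq:SDE}
Y_t=\int_0^ta_s\Sigma_s(Y)\,dW_s+\alpha\lambda\int_0^ta_sF_s(Y)\,ds .
\end{equation}

\begin{prop}\label{prop:SDE}
Pathwise uniqueness holds for \eqref{eq:SDE}, and there is a strong solution.
\end{prop}

\begin{proof}
{\it Step 1. Change of measure.} Without its drift, \eqref{eq:SDE} is solved explicitly on the successive intervals $[kr,(k+1)r]$. For this solution, and by Gr\"onwall's lemma for any solution of \eqref{eq:SDE}, the variable $\|Y\|_T$ has a Gaussian tail. So $\alpha\lambda F(Y)/\Sigma(Y)$ satisfies Novikov's condition on short intervals, and its stochastic exponential is a martingale \citep[Corollary~3.5.14]{KS}. The drift can thus be added or removed by Girsanov's theorem on any bounded time interval. In particular, weak solutions exist there.

\medskip\noindent
{\it Step 2. Pathwise uniqueness.} Let $Y^1,Y^2$ be two solutions with the same $(\cG_t)$ and $W$. Fix $T$, and let $\tilde P$ be an equivalent probability on $\cG_{T+r}$ under which $Y^1=\int a\Sigma(Y^1)\,d\tilde W$ for a Brownian motion $\tilde W$. Define the stopping time $\theta=T\wedge\inf\{t:Y^1_t\ne Y^2_t\}$, and let $\delta\le r\wedge1$. The two diffusion coefficients agree up to time $\theta+r$. Hence, for $u\le\delta$,
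\begin{equation}\label{eq:diff}
|Y^1_{\theta+u}-Y^2_{\theta+u}|\le C_T\int_0^u|F_{\theta+s}(Y^1)-F_{\theta+s}(Y^2)|\,ds .
\end{equation}
For $\eta\in(0,1]$, put
$$
h_t=\eta\big((t-\theta)^+\big)^{3/4},\qquad R_u=F_{\theta+u}(Y^1-h)-F_{\theta+u}(Y^1+h)\ge0 .
$$
Under $\tilde P$ and given $\cG_\theta$, the increments of $Y^1$ on $[\theta,\theta+r]$ form a Wiener integral with a deterministic integrand. Since $\int_\theta^{\theta+u}\dot h^2=\frac98\eta^2\sqrt u$, inequality \eqref{eq:CM} and the linear growth of $F$ give
\begin{equation}\label{eq:R}
\tilde\E R_u\le C_T\,\eta\,u^{1/4},\qquad u\le\delta .
\end{equation}
Let $u_\eta=\inf\{u>0:|Y^1_{\theta+u}-Y^2_{\theta+u}|\ge\eta u^{3/4}\}$. The right-hand side of \eqref{eq:diff} is $O(u)$, so $u_\eta>0$. On $[0,\theta+u_\eta]$, the path $Y^2$ lies between $Y^1-h$ and $Y^1+h$. By monotonicity of $F$, the integrand in \eqref{eq:diff} is at most $R_s$ for $s\le u_\eta$. On the event $\{u_\eta\le\delta\}$ we deduce that $\eta u_\eta^{3/4}\le C_T\int_0^{u_\eta}R_s\,ds$, and therefore that
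$$
\eta\le C_T\int_0^\delta s^{-3/4}R_s\,ds .
$$
By \eqref{eq:R} and Markov's inequality, $\tilde P(u_\eta\le\delta)\le C_T\sqrt\delta$, and this bound does not depend on $\eta$. As $\eta\downarrow0$, the events $\{u_\eta\le\delta\}$ increase, and their union contains $\{\theta<T\}$. So $\tilde P(\theta<T)\le C_T\sqrt\delta$ for all small $\delta$, which proves pathwise uniqueness.

Weak existence and pathwise uniqueness imply strong existence, by the Yamada--Watanabe theorem for path dependent coefficients \citep[Theorem~IV.1.1]{IW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
Consider a solution in the sense of Definition~\ref{def:sol}, and define $Y$ by \eqref{eq:Y}. By Proposition~\ref{prop:stable}, $Y$ is almost surely stable. By \eqref{eq:sandwich}, $L=S^+(Y)$. Hence $(X,M)=(X,M)[\xi+Y-\alpha aS^+(Y)]$, and $\mu_{s-r}(f)=\Sigma_s(Y)^2$ for almost every $s$. So $Y$ solves \eqref{eq:SDE}, and Item~1 follows from Proposition~\ref{prop:SDE}.

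Conversely, let $Y$ be the strong solution of \eqref{eq:SDE}. It is almost surely stable by Proposition~\ref{prop:stable}. So $L=S^+(Y)=S(Y)$ is physical for $Y$, and it is adapted to the augmented filtration of $W$. By \eqref{eq:Y}, the process $(X,M)[\xi+Y-\alpha aL]$ is a strong solution. It is a solution for every filtration $(\cG_t)$ allowed in Definition~\ref{def:sol}, and by Item~1 it is the only one.
\end{proof}

\section{Proof of Theorem~\ref{thm:conv}}\label{sec:conv}

We first extract a limit of the common input and recognize a Brownian motion in it. We then compare the particles with an auxiliary system, to show that their empirical measure is asymptotically a function of this input.

\subsection{Tightness}

The process $H^N$ is a martingale with predictable bracket
$$
A^N_t=\int_0^t\frac1N\sum_{j=1}^Nf(X^{N,j}_{s-r})\,ds .
$$

\begin{prop}\label{prop:tight}
The sequence $(H^N,A^N,L^N)$ is tight in $D(\R_+,\R)\times C(\R_+,\R)\times L^1_{\rm loc}(\R_+)$. For any limit $(H,A,L)$ there are a filtration $(\cG_t)$ and a $(\cG_t)$-Brownian motion $W$ such that $L$ is adapted and $H=\int_0^\cdot\dot A_s^{1/2}\,dW_s$. The process $Y$ defined from $(H,L)$ by \eqref{eq:Y} is almost surely stable.
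\end{prop}

\begin{proof}
The functions $A^N$ have slopes in $[\inf f,\sup f]$. So $(A^N)$ is tight, and $(H^N)$ is tight by \citet[Theorem~VI.4.13]{JS}. We have $\E\sum_{s\le T}|\Delta H^N_s|^4\le C_T/N$. Hence the limits of $H^N$ are continuous, and $\sup_N\E\|H^N\|_T^4<\infty$ by the Burkholder--Davis--Gundy inequality. By Lemma~\ref{lem:apriori}, $L^N_T$ is bounded in $L^1(P)$. Since $L^N$ is monotone, it is tight in $L^1_{\rm loc}$.

Let $(H,A,L)$ be a limit, where we take the nondecreasing c\`adl\`ag version of $L$. Let $(\cG_t)$ be the usual augmentation of the filtration generated by $(H_t,\int_0^tL_s\,ds,A_{t+r})$. In the finite system, $A^N_{t+r}$ is known at time $t$. By the bound on fourth moments, the martingale property of $H^N$ and of $(H^N)^2-A^N$ therefore passes to the limit, and $H$ is a continuous $(\cG_t)$-martingale with bracket $A$. By L\'evy's theorem, $W=\int_0^\cdot\dot A_s^{-1/2}\,dH_s$ is a Brownian motion. Proposition~\ref{prop:stable} applies with $v=a\dot A^{1/2}$ and $c=\alpha\lambda aL$.
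\end{proof}

This is the only place where the form of $H^N$ is used, and the proof applies equally to the variant in Theorem~\ref{thm:conv}.

\subsection{The auxiliary system}

For a deterministic continuous path $y$, the auxiliary system consists of the particles $(X,M)[z^i(y)]$, where
$$
z^i(y)=\xi^i+y-\alpha aS(y).
$$
They have the same initial positions and the same Brownian motions $B^i$ as the original particles, but they are independent. We denote their common law on $E$ by $\mathfrak m(y)$. Put
$$
D^N(y)=\sup\Big\{\big|\Gamma^{Q^N}_y[S(y)^{t,x}]_t-\Gamma_y[S(y)^{t,x}]_t\big|:\ (t,x)\text{ in the graph of }S(y),\ t<T\Big\}.
$$

\begin{lem}\label{lem:aux}
Let $y$ be continuous, $\eps>0$ and $\eta=\eps/(3\alpha a_T)$.
\begin{itemize}
\item[(i)] $D^N(y)\to0$ almost surely. If $\iota=0$, then $P(D^N(y)>\eta)\le2e^{-2N\eta^2}$.
\item[(ii)] On the event where $\|Y^N-y\|_T\le\eps$ and $D^N(y-2\eps)\vee D^N(y+2\eps)\le\eta$, we have, on $[0,T)$ and for all $i$,
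$$
S(y+2\eps)-3\eta\le L^N\le S(y-2\eps)+3\eta,\qquad z^i(y-2\eps)\le\xi^i+Y^N-\alpha aL^N\le z^i(y+2\eps).
$$
\end{itemize}
\end{lem}

\begin{proof}
(i) Parametrize the graph of $S(y)$ by $s=t+x$. For each $\xi$, the integer $M_t[\xi+y-\alpha aS(y)^{t,x}]$ is a nondecreasing right-continuous function of $s$. It is thus of the form $\sum_{k\ge1}\un_{\{s_k(\xi)\le s\}}$, and for $t<T$ it is bounded by an integrable variable. Apply the Glivenko--Cantelli theorem to each $s_k$, and the law of large numbers to the tail of the sum. If $\iota=0$ there is a single term, and the bound is the Dvoretzky--Kiefer--Wolfowitz inequality \citep{Massart}.

(ii) We use Lemma~\ref{lem:comp} twice, with $Q=Q^N$. The upper bound on $L^N$ follows by taking $\ell=L^N$ with input $Y^N$, and $\ell'=S(y-2\eps)$ with input $y-2\eps$. The lower bound follows by taking $\ell=S(y+2\eps)$ with input $y+2\eps$, and $\ell'=L^N$ with input $Y^N$. The second pair of inequalities is a consequence of the first, since $3\alpha a_T\eta=\eps$.
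\end{proof}

Note that (ii) is a pathwise statement. It does not require $Y^N$ to be independent of the particles.

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
{\it Step 1.} Fix $y$ and $\eps$. Suppose that two paths $z,z'$ both lie between $z^i(y-2\eps)$ and $z^i(y+2\eps)$ on $[0,T)$. By Lemma~\ref{lem:one}(i), the distance in $E$ between $(X,M)[z]$ and $(X,M)[z']$ is at most
$$
C_T\int_0^T\Big(\eps+g^{2\eps}_t(y)+M_t[z^i(y-2\eps)]-M_t[z^i(y+2\eps)]\Big)\,dt .
$$
These bounds are i.i.d.\ in $i$, and the difference of the two counts has expectation $g^{2\eps}_t(y)$. Moreover the empirical measure of the auxiliary system converges to $\mathfrak m(y)$ in $\mathcal P_1(E)$, by the law of large numbers. Set $\omega(y,\eps)=C_T\int_0^T(\eps+g^{2\eps}_t(y))\,dt$, with $C_T$ large enough. Lemma~\ref{lem:aux} then gives
\begin{equation}\label{eq:close}
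P\Big(\|Y^N-y\|_T\le\eps,\ \mathcal W_1\big(\mu^N,\mathfrak m(y)\big)>\omega(y,\eps)\Big)\longrightarrow0 .
\end{equation}
The same estimate shows that $\mathcal W_1(\mathfrak m(y'),\mathfrak m(y))\le\omega(y,\eps)$ whenever $\|y'-y\|_T\le\eps$.

\medskip\noindent
{\it Step 2.} Take a subsequence along which $(H^N,A^N,L^N)$ converges in distribution to $(H,A,L)$. By Skorohod's theorem we may assume that the convergence is almost sure, on a space which carries a copy of the $N$-particle system for each $N$. Then $\|Y^N-Y\|_T\to0$.

Fix a dense sequence in $C([0,T],\R)$, and let $y_\eps$ be its first element at distance less than $\eps/2$ from $Y$. With probability arbitrarily close to $1$, $y_\eps$ belongs to a fixed finite set. So \eqref{eq:close} implies that
$$
P\Big(\mathcal W_1\big(\mu^N,\mathfrak m(Y)\big)>2\omega(y_\eps,\eps)\Big)\longrightarrow0 .
$$
We have $g^{2\eps}(y_\eps)\le g^{3\eps}(Y)$, and $Y$ is stable. Thus $\omega(y_\eps,\eps)\to0$ almost surely as $\eps\to0$. We conclude that $\mu^N\to\mathfrak m(Y)$ in probability.

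\medskip\noindent
{\it Step 3.} Integrating the second coordinate against $\mu^N$ shows that $L=S(Y)=S^+(Y)$. Integrating $f$ of the first coordinate shows that $A_t=\int_0^t\Sigma_s(Y)^2\,ds$; for $s<r$ this is the law of large numbers for the $X^i_0$. Since $T$ is arbitrary, $Y$ solves \eqref{eq:SDE} with the Brownian motion $W$ of Proposition~\ref{prop:tight}. By Proposition~\ref{prop:SDE}, it is the strong solution. Therefore $\mathfrak m(Y)$ is a function of $W$, and it equals $\cL((X,M)|W)$ for the solution of Theorem~\ref{thm:wp}. The limit does not depend on the subsequence, which ends the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:rate}}\label{sec:rate}

Here we take $\lambda=0$, so that $a=1$, $Y=\rho W$ and $Y^N=H^N$. All the functions $S(y)$ take values in $[0,1]$. We need a quantitative form of Proposition~\ref{prop:stable}.

\begin{prop}\label{prop:lip}
Let $\Psi_t(\eps)=S^+(Y-\eps)_t-S^-(Y+\eps)_t$. Then $\E\Psi_t(\eps)\le C\eps$ for all $t\ge0$ and $\eps>0$.
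\end{prop}

\begin{proof}
{\it Step 1. Short times.} We claim that there are $\delta_0,x_1>0$ with the following property. If $\delta\le\delta_0$, $\eps\le x_1$ and $y\ge-x_1$ on $[0,\delta]$, then
$$
g^\eps(y)\le d:=\frac{4\eps}{\alpha\eta_0}\qquad\text{on }[0,\delta).
$$
Put $\ell=S(y+\eps)$ and $R_t=\sup_{s\le t}(\alpha\ell_s-y_s-\eps-\beta B_s)$, which is independent of $X_0$. By Lemma~\ref{lem:min}, $\ell\le S(-x_1)_\delta\le C(\sqrt\delta+x_1)$ on $[0,\delta)$. So, if $\delta_0$ and $x_1$ are small enough, $\|q\|_\infty P(R_t+2\eps+\alpha d>x_0)\le\eta_0/(2\alpha)$ for $t<\delta$. It follows that
$$
\Gamma_{y-\eps}[\ell+d]_t-\ell_t=P(R_t<X_0\le R_t+2\eps+\alpha d)\le\Big(1-\frac{\eta_0}2\Big)\Big(\frac{2\eps}\alpha+d\Big)\le d .
$$
Thus $\ell+d$ is a supersolution on $[0,\delta)$ for $y-\eps$, and the claim follows.

Apply Lemma~\ref{lem:catch} with $u=\delta$, $\gamma=0$ and $m=d$. Under the same conditions on $\delta$, $\eps$ and $y$, we obtain
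\begin{equation}\label{eq:ramp}
S(y-\eps)\le S(y+\eps-h)+d\quad\text{on }\R_+,\qquad h_t=(2\eps+\alpha d)\min(t/\delta,1).
\end{equation}

\medskip\noindent
{\it Step 2. Averaging.} Since $\Psi_t\le1$, we may suppose that $2\eps\le x_1$. For $j\ge0$, let $\delta_j=2^{-j}\delta_0$ and $\mathcal B_j=\{y:\min_{[0,\delta_j]}y<-x_1\}$, and let $\mathcal B_{-1}$ be the whole path space. These sets decrease. Their probabilities $p_j=P(Y\in\mathcal B_j)$ satisfy $p_j\le2\exp(-x_1^2/(2\rho^2\delta_j))$ for $j\ge0$.

Put $\Phi(y)=S^-(y+\eps)_t$. We use \eqref{eq:ramp} with $2\eps$ in place of $\eps$ and with $\delta=\delta_j$, and we call $h^j$ the corresponding shift. On the event $\{Y\notin\mathcal B_j\}$ it gives
$$
\Psi_t(\eps)\le\Phi(Y-h^j)-\Phi(Y)+C\eps .
$$
The difference $\Phi(Y-h^j)-\Phi(Y)$ is nonnegative, and $Y\in\mathcal B_{j-1}$ implies $Y-h^j\in\mathcal B_{j-1}$. With $\Phi_j=\Phi\un_{\mathcal B_{j-1}}$, we therefore have
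$$
\E\big[\Psi_t(\eps);\,Y\in\mathcal B_{j-1}\setminus\mathcal B_j\big]\le\E\Phi_j(Y-h^j)-\E\Phi_j(Y)+C\eps\,p_{j-1}.
$$
If $\eps^2\le\delta_j$, then \eqref{eq:CM} bounds the right-hand side by $C\eps\,\delta_j^{-1/2}p_{j-1}^{1/2}$. If $\eps^2>\delta_j$, the same bound holds for the left-hand side because $\Psi_t\le1$. These bounds sum to at most $C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We condition on $(H^N,W)$, and we work on the event $\{\|H^N-Y\|_T\le\eps\}$. Its complement contributes at most its probability, since $|L^N_t-L_t|\le1$. For $k\ge0$, put $\eps_k=2^k\eps$ and $e_k=\Psi_t(2\eps_k)+\eps_k/\alpha$.

We apply Lemma~\ref{lem:aux} with $y=Y$ and with $\eps_k$ in place of $\eps$. Since $L_t$ lies between $S(Y+2\eps_k)_t$ and $S(Y-2\eps_k)_t$, the conditional probability that $|L^N_t-L_t|>e_k$ is at most
$$
4\exp\big(-2N\eps_k^2/(9\alpha^2)\big)\le4\exp\big(-2\cdot4^k/(9\alpha^2)\big).
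$$
Now $|L^N_t-L_t|\le e_0+\sum_{k\ge1}e_k\un_{\{|L^N_t-L_t|>e_{k-1}\}}$, and $\E e_k\le C2^k\eps$ by Proposition~\ref{prop:lip}. Summing over $k$ gives the bound $C\eps$. No constant in this section depends on $t$ or $T$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:one}}

We write $U,M,I$ for the objects attached to $z$, and $U',M',I'$ for those attached to $z'$.

We start with (ii). If $\iota=0$ and $k\ge1$ there is nothing to prove. So we assume that $\iota=1$ or $k=0$. For $s\ge u$, set $\tilde U_s=U_s+ka_s$ and $\tilde M_s=M_s-k$. Then $G(s,\tilde U_s,\tilde M_s)=G(s,U_s,M_s)+\lambda ka_s$, and so
$$
\tilde U_s=z_s+I_u+ka_u+\int_u^sG(v,\tilde U_v,\tilde M_v)\,dv,\qquad U'_s=z'_s+I'_u+\int_u^sG(v,U'_v,M'_v)\,dv .
$$
By assumption, $z'_s+I'_u\le z_s+I_u+ka_u$ on $[u,t]$. Suppose that $\tilde M>M'$ somewhere on $[u,t]$. Since both paths are right-continuous and piecewise constant, there is a first such time $\theta$. On $[u,\theta)$ we have $\tilde M\le M'$, and the monotonicity of $G$ gives
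$$
(U'_s-\tilde U_s)^+\le2\lambda\int_u^s(U'_v-\tilde U_v)^+\,dv\qquad\text{for }s\in[u,\theta].
$$
Hence $U'\le\tilde U$ on $[u,\theta]$. For $s$ in this interval,
$$
n(U_s/a_s)-k\le n(\tilde U_s/a_s)\le n(U'_s/a_s)\le M'_\theta .
$$
As also $M_{u-}-k\le M'_{u-}$, we get $\tilde M_\theta\le M'_\theta$, a contradiction. This proves (ii).

With $u=0$ and $k=0$, the same argument gives $M'\ge M$ and $U'\le U$, and then $I'\le I$. Finally $U-U'=z-z'+I-I'$, so that
$$
I_t-I'_t\le\int_0^t\big(2\lambda(z_s-z'_s+I_s-I'_s)+\lambda a_s(M'_s-M_s)\big)\,ds .
$$
Gr\"onwall's lemma completes the proof of (i). \qed

\subsection{A priori estimates}

\begin{proof}[Proof of Lemma~\ref{lem:min}(i)]
If $\iota=0$, the constant $1$ is a supersolution. Let $\iota=1$ and $V=U[\xi+y-\alpha a\ell]/a$. Since $M_t\le1+\|V\|_t$, for $t\le T'\le T+1$ we have
$$
\|V\|_t\le\|\xi\|_{T'}+\|y\|_{T'}+\alpha\ell_t+c_T\int_0^t(1+\|V\|_s)\,ds
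$$
for some constant $c_T$. Take $\ell_t=Ae^{\kappa t}$ with $\kappa>c_T$. By Gr\"onwall's lemma,
$$
\Gamma_y[\ell]_t\le1+\E\|V\|_t\le C_T(1+\|y\|_{T'})+\frac{\alpha\kappa}{\kappa-c_T}\,\ell_t .
$$
As $\alpha<1$, we can choose $\kappa$ such that $\alpha\kappa<\kappa-c_T$. Then $\ell$ is a supersolution on $[0,T')$ when $A$ is a large multiple of $1+\|y\|_{T'}$. Let $T'$ decrease to $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:min}(ii)]
Put $\kappa=\sqrt\delta+\|y\|_{2\delta}$. We show that the constant $\ell=A\kappa$ is a supersolution on $[0,2\delta)$, if $A$ is large and then $\kappa$ is small. Let $(U,M)$ solve \eqref{eq:one} with $z=\xi+y-\alpha a\ell$, and set
$$
R=\|\xi-X_0\|_{2\delta}+\|y\|_{2\delta}+\alpha a_{2\delta}A\kappa+2\delta a_{2\delta}\sup_t|b(t,0)| .
$$
This variable is independent of $X_0$. Before the first firing, $U>0$ and so $G(s,U_s,0)\ge a_sb(s,0)$. Hence $M_{2\delta}\ge1$ implies $X_0\le R$.

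If $\iota=1$, then $U/a+M>0$ at all times, which gives $G(s,U_s,M_s)\ge a_sb(s,0)-\lambda a_sM_s$. So $M_{2\delta}\le1+R+2\delta\lambda a_{2\delta}M_{2\delta}$. When $2\delta\lambda a_{2\delta}\le1/4$, the inequality $M_{2\delta}\ge2$ thus implies $R\ge1/2$ and $M_{2\delta}\le4R$.

In both cases, $M_{2\delta}\le\un_{\{X_0\le R\}}+8R^2$. By Assumption~\ref{ass:3},
$$
\E M_{2\delta}\le\frac{1-\eta_0}\alpha\,\E R+(8+x_0^{-2})\,\E R^2\le(1-\eta_0)a_{2\delta}A\kappa+C\kappa+C(1+A^2)\kappa^2 .
$$
For $A=4C/\eta_0$ and $\kappa$ small enough, the right-hand side is at most $A\kappa$.
\end{proof}

\begin{lem}\label{lem:apriori}
The finite system satisfies $L^N_T\le C_T\big(1+\|H^N\|_T+N^{-1}\sum_i(X^i_0+\|B^i\|_T)\big)$.
\end{lem}

\begin{proof}
Only the case $\iota=1$ needs a proof. Let $v_t=N^{-1}\sum_i\|V^{N,i}\|_t$. Then $L^N_t\le1+v_t$, and \eqref{eq:finite} gives
$$
v_t\le\frac1N\sum_{i=1}^N(X^i_0+\beta\|B^i\|_T)+\|H^N\|_T+\alpha(1+v_t)+C\int_0^t(1+v_s)\,ds .
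$$
Since $\alpha<1$, Gr\"onwall's lemma applies. The argument is valid up to any firing time, and $H^N$ has finitely many jumps on $[0,T]$ because $f$ is bounded. So the firing times cannot accumulate.
\end{proof}

\end{document}
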